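\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Rep}{{\sf Rep}}
\newcommand{\bbC}{\mathbb C}
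\newcommand{\bbG}{\mathbb G}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\hG}{\widehat{\mathbb G}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{{\sf E}}
\newcommand{\sF}{{\sf F}}
\newcommand{\sG}{{\sf G}}
\newcommand{\sU}{{\sf U}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\vtimes}{\mathbin{\overline{\otimes}}}

\begin{document}
\title{Realizations of fiber functors and weak amenability of discrete quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a discrete quantum group which is not weakly amenable and does not have the Haagerup property, although its reduced C*-algebra has the completely contractive approximation property, and its von Neumann algebra has both the weak* completely contractive approximation property and the Haagerup property.
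Hence the theorems of Haagerup and Choda, which are known for unimodular discrete quantum groups, fail without unimodularity.

The example is the realization of the algebra object $\cO(SU_q(3))$ through a non-standard fiber functor on $\Rep(SU_q(2))$.
It also shows that neither weak amenability nor the Haagerup property is invariant under monoidal equivalence.
\end{abstract}

\tableofcontents

\section{Introduction}

Weak amenability and the Haagerup property both originate in Haagerup's work on free groups \cite{Haa79,CH89}.
Much of their usefulness comes from the fact that, for a discrete group $\Gamma$, they can be read off from its operator algebras.
Choda showed that $\Gamma$ has the Haagerup property exactly when $L\Gamma$ does \cite{Cho83}.
Haagerup showed that the Cowling--Haagerup constants satisfy
\begin{equation}
\label{eq:HaagerupTheorem}
\Lambda_\cb(\Gamma)=\Lambda_\cb(C^*_r\Gamma)=\Lambda_\cb(L\Gamma),
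\end{equation}
so that $\Gamma$ is weakly amenable exactly when $C_r^*\Gamma$ has the completely bounded approximation property \cite{Haa16}.

Both properties make sense for the discrete dual $\hG$ of a compact quantum group $\bbG$, and they always pass from $\hG$ to its operator algebras.
When $\hG$ is \emph{unimodular}, Kraus and Ruan proved \eqref{eq:HaagerupTheorem} \cite{KR99}, and Daws, Fima, Skalski and White proved Choda's theorem \cite{DFSW16}.
These proofs average an arbitrary map on $L^\infty(\bbG)$ into a multiplier, which requires the Haar state to be a trace.
Crann obtained averaging results under inner amenability hypotheses \cite{Cra19}.
Whether the two theorems hold for all discrete quantum groups has remained open; see \cite{Bra17,DKV24} for accounts of the subject.

A second problem has the same source.
The \emph{central} versions of the two properties depend only on the rigid C*-tensor category $\Rep(\bbG)$ \cite{Fre13,DFY14,PV15}.
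They agree with the ordinary versions in the unimodular case, but not in general \cite{Ara18}.
It has not been known whether the ordinary versions depend only on $\Rep(\bbG)$.

In this article, we answer these questions in the negative.
We write CCAP for the completely contractive approximation property.

\begin{thmalpha}
\label{thm:Main}
For every $0<q\leq 2-\sqrt3$, there is a compact matrix quantum group $\bbG$, monoidally equivalent to $SU_q(3)$, with the following properties.
\begin{enumerate}[(1)]
\item
$C_r(\bbG)$ has the {\rm CCAP}, and $L^\infty(\bbG)$ has the weak* {\rm CCAP} and the Haagerup property.
\item
$\hG$ does not have the Haagerup property.
\item
$\hG$ is not weakly amenable.
\end{enumerate}
In particular, $\Lambda_\cb(C_r(\bbG))=\Lambda_\cb(L^\infty(\bbG))=1$, whereas $\Lambda_\cb(\hG)=\infty$.
\end{thmalpha}

Our construction can be phrased using the \emph{realization} of Jones and Penneys \cite{JP19}.
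They separate an operator algebra into an algebra object in a tensor category and a representation of that category.
The algebra is recovered as a coend, and one may change the representation while keeping the algebra object.
In these terms, $\cO(SU_q(3))$ is viewed as an algebra object through left and right translation by $SU_q(2)$, and we replace the forgetful functor on $\Rep(SU_q(2))$ by a fiber functor of larger dimension.
This algebra object is not connected, since its base algebra is a quantum disc.
Cutting down by a minimal projection of the disc gives a connected one, whose realization we can identify.
This yields an explicit model for $C_r(\bbG)$ (Theorem \ref{thm:Model}), from which we derive all three statements.

The guiding classical example is $\Gamma\ltimes\bbC^2$, for a cocompact lattice $\Gamma\subset SL_2(\bbC)$.
Its reduced C*-algebra is an extension of $C^*_r\Gamma$ by a nuclear ideal.
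Nevertheless, the normal subgroup $\bbC^2$ obstructs the Haagerup property through relative property (T), as in \cite{Kaz67}, and it obstructs weak amenability, as in \cite{Haa16,Oza12}.
Our $\hG$ behaves in the same way, but it is discrete.
The role of $\Gamma$ is played by the dual of a free orthogonal quantum subgroup $\bbH\subset\bbG$.
No quantum subgroup of $\hG$ corresponds to $\bbC^2$, so we must work with the homogeneous space $\bbG/\bbH$ instead.

Relative property (T) takes the form of an operator inequality in $C_u(\bbG)$ (Theorem \ref{thm:RelativeT}).
For weak amenability, we adapt Ozawa's convexity argument \cite{Oza12} to prove the following general obstruction.

\begin{thmalpha}
\label{thm:InvariantState}
Let $\bbH$ be a closed quantum subgroup of a compact quantum group $\bbG$ such that restriction extends to a $*$-homomorphism $C_r(\bbG)\to C_r(\bbH)$.
If $\hG$ is weakly amenable, then $L^\infty(\bbG/\bbH)$ has a state which is invariant under the adjoint action of $\hG$.
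\end{thmalpha}
\noindent
In our example, $L^\infty(\bbG/\bbH)$ contains the linking algebra between $\bbH$ and $SU_q(2)$, which carries no invariant state.

We use the fiber functors and linking algebras of Bichon, De Rijdt and Vaes \cite{BDRV06}.
The nuclearity of these linking algebras was exploited earlier by Vaes and Vergnioux \cite{VV07}.
On the algebraic level, our fiber functor on $\Rep(SU_q(3))$ is closely related to the gluing of Hecke symmetries \cite{Gur91,MM96}.
Our model is patterned on Soibelman's representations of $\cO(SU_q(3))$ \cite{KS98}.

\subsection*{Applications}

Since the dual of $SU_q(3)$ is amenable, Theorem \ref{thm:Main} settles the second problem as well.

\begin{coralpha}
\label{cor:Monoidal}
Neither weak amenability nor the Haagerup property of $\hG$ is invariant under monoidal equivalence of $\bbG$.
\end{coralpha}
\noindent
In contrast, every compact quantum group monoidally equivalent to $SU_q(2)$ has a dual with both properties \cite{DFY14}.

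The two classical theorems also fail for full factors.

\begin{coralpha}
\label{cor:Full}
There is a finitely generated discrete quantum group which is not weakly amenable and does not have the Haagerup property, whose von Neumann algebra is a full factor with the weak* {\rm CCAP} and the Haagerup property.
\end{coralpha}

Two related questions are not settled here.
We do not decide whether nuclearity of $C_r(\bbG)$ implies amenability of $\hG$.
Also, our $\hG$ has the Haagerup--Kraus approximation property (Proposition \ref{prop:AP}), so it says nothing about the analogous problem for that property.

\section{Background}

Our references are \cite{NT13} for compact quantum groups and rigid C*-tensor categories, and \cite{BO08} for approximation properties of operator algebras.
We suppress all tensorators.
The symbols $\odot$, $\otimes$ and $\vtimes$ denote the algebraic, minimal and von Neumann tensor products of algebras.

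\subsection{Approximation properties}
\label{sec:Definitions}

For a compact quantum group $\bbG$, let $\cO(\bbG)$ be its Hopf $*$-algebra, with counit $\varepsilon$ and Haar state $h$.
Its universal, reduced and von Neumann completions are $C_u(\bbG)$, $C_r(\bbG)$ and $L^\infty(\bbG)$.
For $x\in\Rep(\bbG)$, we write $u^x\in B(H_x)\odot\cO(\bbG)$ for the corresponding unitary, and $\chi_x=(\Tr\otimes\id)(u^x)$ for its character.

A linear functional $\mu$ on $\cO(\bbG)$ has Fourier coefficients $\widehat\mu(x)=(\id\otimes\mu)(u^x)$, and it defines the \emph{multiplier} $\Theta_\mu=(\mu\otimes\id)\Delta$.
We call $\mu$ \emph{finitely supported}, respectively $c_0$, if the function $x\mapsto\|\widehat\mu(x)\|$ on $\Irr(\bbG)$ is.
The finitely supported functionals are exactly those of the form $h(\,\cdot\,f)$ with $f\in\cO(\bbG)$.
So they are normal on $L^\infty(\bbG)$, and $\mu(\,\cdot\,f)$ is finitely supported whenever $\mu$ is.

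\begin{defn}[\cite{KR99,DFSW16,Bra17}]
The discrete quantum group $\hG$
\begin{itemize}
\item
is \emph{weakly amenable} if $\varepsilon$ is the pointwise limit on $\cO(\bbG)$ of a net of finitely supported functionals $\mu_i$ with $\sup_i\|\Theta_{\mu_i}:C_r(\bbG)\to C_r(\bbG)\|_\cb<\infty$, and
\item
has the \emph{Haagerup property} if $\varepsilon$ is the pointwise limit of a net of $c_0$ states on $C_u(\bbG)$.
\end{itemize}
\end{defn}

A C*-algebra has the CCAP if its identity map is a point-norm limit of finite rank complete contractions.
The weak* CCAP of a von Neumann algebra is defined using normal maps and point-weak* limits.
We use the Haagerup property for arbitrary von Neumann algebras from \cite{CS15a,OT15}.
The two definitions agree, and they do not depend on a choice of state \cite{COST14}.
Every injective von Neumann algebra has the weak* CCAP \cite{BO08} and the Haagerup property \cite{OT15}.

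\subsection{Realizations of pairs of fiber functors}
\label{sec:Realizations}

Let $\sE,\sF$ be unitary fiber functors on a rigid C*-tensor category $\cC$.
The algebraic realization \cite[\S4.1]{JP19} of the covariant functor $\sF$ against the contravariant functor $\sE^*$ is the $*$-algebra
$$
\cO(\sE,\sF)=\bigoplus_{x\in\Irr(\cC)}\sF(x)\otimes\sE(x)^*.
$$
This is the linking algebra of \cite{BDRV06}.
We recall its properties from \cite[\S3]{BDRV06} and \cite[\S2.3]{NT13}.

The algebra $\cO(\sE,\sF)$ is spanned by the entries of unitaries $U^x\in B(\sF(x),\sE(x))\odot\cO(\sE,\sF)$ which satisfy
\begin{equation}
\label{eq:Coend}
U^{1}=1,\qquad U^{x\otimes y}=U^x_{13}U^y_{23},\qquad \sE(T)U^x=U^y\sF(T)\quad\text{for }T\in\cC(x,y).
\end{equation}
Every family of unitaries over a unital $*$-algebra satisfying \eqref{eq:Coend} is the image of $(U^x)$ under a unique $*$-homomorphism.
In particular, a third fiber functor $\sG$ gives a \emph{cocomposition} $\Delta:\cO(\sE,\sF)\to\cO(\sE,\sG)\odot\cO(\sG,\sF)$ with $U^x\mapsto U^x_{12}U^x_{13}$.

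The projection $h$ onto the summand $x=1$ is a faithful state, and every cocomposition satisfies
\begin{equation}
\label{eq:Invariance}
(h\otimes\id)\Delta=h(\,\cdot\,)1,\qquad(\id\otimes h)\Delta=h(\,\cdot\,)1.
\end{equation}
The state $h$ remains faithful on the von Neumann algebra generated in its GNS representation.
We call the norm closure in this representation the \emph{reduced completion}.
Finally, $\cO(\sF,\sF)$ is the Hopf $*$-algebra of a compact quantum group, and $x\mapsto U^x$ is a unitary tensor equivalence from $\cC$ onto its representation category.

\subsection{Fiber functors on \texorpdfstring{$\Rep(SU_q(2))$}{Rep(SUq(2))}}

Fix $0<q<1$.
The fundamental object $W$ of $\Rep(SU_q(2))$ is given by the unitary
$\left(\begin{smallmatrix}\alpha&-q\gamma^*\\ \gamma&\alpha^*\end{smallmatrix}\right)$.
It is self-dual through the invariant vector $\zeta=e_1\otimes e_2-q\,e_2\otimes e_1$.

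By \cite[\S5]{BDRV06}, the unitary fiber functors $\sF$ on $\Rep(SU_q(2))$ with $\dim\sF(W)=n$ are given by the matrices $F\in GL_n(\bbC)$ with $F\overline F=-1$ and $\Tr(F^*F)=q+q^{-1}$.
The associated compact quantum group is the free orthogonal quantum group $O_F^+$.
De Commer, Freslon and Yamashita proved that the dual of every $O_F^+$ is weakly amenable with constant $1$, so that $C_r(O_F^+)$ has the CCAP \cite{DFY14}.

\begin{ex}
\label{ex:Existence}
If $q\leq2-\sqrt3$, then $q+q^{-1}\geq4$, and there is an $s>0$ with $2(s^2+s^{-2})=q+q^{-1}$.
The direct sum of two copies of $\left(\begin{smallmatrix}0&s\\-s^{-1}&0\end{smallmatrix}\right)$ then gives a fiber functor with $n=4$.
\end{ex}

\begin{nota}
\label{nota:Linking}
From now on, we use the following data.
\begin{itemize}
\item
$\sU$ is the forgetful functor on $\Rep(SU_q(2))$, and $\sF$ is a unitary fiber functor with $n=\dim\sF(W)\geq3$.
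\item
$\bbH=O_F^+$ is given by $\cO(\bbH)=\cO(\sF,\sF)$, with unitaries $v^y$.
\item
$\cL=\cO(\sF,\sU)$ and $\cR=\cO(\sU,\sF)$, with unitaries $a^y$ and $b^y$. Their reduced completions are $L$ and $R$.
\end{itemize}
We omit the superscript when $y=W$.
Thus $a$ is an $n\times2$ matrix with columns $a_1,a_2$, and $b$ is a $2\times n$ matrix with rows $b_1,b_2$.
\end{nota}

The next lemma is a special case of \cite{DLRZ02}.
We include its short proof.

\begin{lem}
\label{lem:Nuclear}
The {\rm C*}-algebras $L$ and $R$ are nuclear, and they are the universal {\rm C*}-completions of $\cL$ and $\cR$.
\end{lem}
\begin{proof}
Let $R_u$ be the universal completion of $\cR$, let $D$ be a unital C*-algebra, and put $C=R_u\otimes_{\max}D$.
Since $SU_q(2)$ is coamenable, its Haar state is faithful on $C_u(SU_q(2))$.
Cocomposition extends to $\delta:C\to C_u(SU_q(2))\otimes C$, which is injective because $(\varepsilon\otimes\id)\delta=\id$.
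Hence the positive map $(h\otimes\id)\delta$ is faithful on $C$.
By \eqref{eq:Invariance}, it sends $f\otimes d$ to $h(f)1\otimes d$, so it factors through $R\otimes D$.
Thus $C\to R\otimes D$ is injective.
The proof for $L$ is symmetric.
\end{proof}

\begin{lem}
\label{lem:Relations}
\mbox{}
\begin{enumerate}[(1)]
\item
The $*$-algebra $\cL$ is generated by the entries of $a_2$, and $\cR$ is generated by the entries of $b_2$.
\item
For a suitable orthonormal basis of $\sF(W)$, there are numbers $\kappa_{jl}>0$ such that $\sum_{j=1}^n\kappa_{jl}\,a_{jl}a_{jk}^*=\delta_{kl}$ for $k,l\in\{1,2\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Z_0=\left(\begin{smallmatrix}0&1\\-q&0\end{smallmatrix}\right)$ and $Z$ be the coefficient matrices of $\zeta$ and $\sF(\zeta)$.
The matrix $Z$ is invertible by the conjugate equations, and we choose the basis so that $Z^*Z$ is diagonal.
By \eqref{eq:Coend}, we have $a_{23}\zeta=a_{13}^*\sF(\zeta)$ and $b_{23}\sF(\zeta)=b_{13}^*\zeta$ in leg notation.
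In terms of transposed matrices, this says
$$
Z_0\,a^t=a^*Z,\qquad Z\,b^t=b^*Z_0.
$$
In particular, $-q\,a_{i1}=\sum_jZ_{ji}a_{j2}^*$ and $b_{1i}^*=\sum_jZ_{ij}b_{2j}$.
Since $W$ generates the category, (1) follows.
Multiplying $a^tZ^{-1}=Z_0^{-1}a^*$ by its adjoint gives $a^t(Z^*Z)^{-1}(a^t)^*=(Z_0^*Z_0)^{-1}$.
This is (2), with $\kappa_{jl}=(Z_0^*Z_0)_{ll}/(Z^*Z)_{jj}$.
\end{proof}

The following lemma replaces the fact that a lattice in $SL_2(\bbC)$ preserves no probability measure on the projective line.

\begin{lem}
\label{lem:NoInvariantState}
There is no state $m$ on $L$ such that $(\id\otimes m)(a(1\otimes f)a^*)=m(f)1$ for all $f\in\cL$.
\end{lem}
\begin{proof}
Suppose $m$ is such a state, so that $\sum_km(a_{ik}fa_{jk}^*)=\delta_{ij}m(f)$.
Take $f=\kappa_{jl}\,a_{il}^*a_{jl}$ and sum over $j$.
By Lemma \ref{lem:Relations}(2), we get
$$
s_{il}:=m(a_{il}a_{il}^*)=\kappa_{il}\,m(a_{il}^*a_{il}).
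$$
Now $\sum_i\kappa_{il}s_{il}=1$ by Lemma \ref{lem:Relations}(2), and $\sum_i\kappa_{il}^{-1}s_{il}=1$ because $a^*a=1$.
Since $\kappa_{il}+\kappa_{il}^{-1}\geq2$, we have $\sum_is_{il}\leq1$ for $l=1,2$.
But $aa^*=1$ gives $\sum_{i,l}s_{il}=n\geq3$, a contradiction.
\end{proof}

\section{A realization of \texorpdfstring{$SU_q(3)$}{SUq(3)}}

In this section, we define $\bbG$ and compute its reduced C*-algebra.

Let $V_{k,l}$ be the irreducible representation of $SU_q(3)$ with highest weight $(k,l)$, and put $V=V_{1,0}$.
There are two standard surjections $\cO(SU_q(3))\to\cO(SU_q(2))$, corresponding to the upper left and lower right corners of the fundamental matrix \cite{KS98}.
Let $\rho:\Rep(SU_q(3))\to\Rep(SU_q(2))$ be restriction to the \emph{upper left} corner, so that $\rho(V)=W\oplus1$.
Fusion and branching rules are the same as for $q=1$.
We need two consequences.
\begin{enumerate}[(F1)]
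\item
$\dim\Hom(1,\rho(V_{k,l}))=1$ for all $k,l\geq0$.
\item
Every irreducible summand of $V^{\otimes k}\otimes\overline V^{\otimes l}$ is either $V_{k,l}$ or some $V_{k',l'}$ with $k'+l'<k+l$.
\end{enumerate}
Indeed, $(l,l)$ is the only row with equal entries which interlaces $(k+l,l,0)$, and subtracting a simple root from $(k,l)$ lowers $k+l$ by one.

\subsection{The quantum group and its matrix model}

\begin{defn}
\label{defn:G}
Let $\bbG$ be the compact quantum group with $\cO(\bbG)=\cO(\sF\rho,\sF\rho)$.
\end{defn}

By construction, $\bbG$ is monoidally equivalent to $SU_q(3)$.
The $*$-algebra $\cO(\bbG)$ is generated by the entries of $u=u^V$, which acts on $\sF(W)\oplus\bbC=\bbC^{n+1}$.
The assignment $u^x\mapsto v^{\rho(x)}$ defines a surjective Hopf $*$-homomorphism $r:\cO(\bbG)\to\cO(\bbH)$.
Hence $\bbH$ acts on $\cO(\bbG)$ by the commuting translations
$$
\delta_L=(r\otimes\id)\Delta,\qquad\delta_R=(\id\otimes r)\Delta.
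$$

From now on, $\alpha$ and $\gamma$ denote the operators on $\ell^2=\ell^2(\bbZ_{\geq0})$ given by
$$
\alpha e_k=\sqrt{1-q^{2k}}\,e_{k-1},\qquad\gamma e_k=q^ke_k.
$$
They satisfy the relations of $SU_q(2)$.
In particular, $\alpha^*\alpha+\gamma^2=1=\alpha\alpha^*+q^2\gamma^2$.
The operator $\alpha$ generates the Toeplitz algebra $\cT$, which contains $\gamma$ and the compact operators $\cK$.
We write $e_{00}$ for the projection onto $\bbC e_0$.
Restricting to the \emph{lower right} corner and applying this representation, we obtain unitaries $g^x\in B(\sU\rho(x))\odot\cT$ for $x\in\Rep(SU_q(3))$.

The unitaries $a^{\rho(x)}_{12}\,g^x_{13}\,b^{\rho(x)}_{14}$ satisfy \eqref{eq:Coend}, because each of the three factors does and their entries lie in commuting algebras.
They therefore define a $*$-homomorphism $\Phi:\cO(\bbG)\to\cL\odot\cT\odot\cR$.
Omitting tensor symbols, we have
\begin{equation}
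\label{eq:Model}
\Phi(u)=
\begin{pmatrix}a_1&a_2&0\\0&0&1\end{pmatrix}
\begin{pmatrix}1&0&0\\0&\alpha&-q\gamma\\0&\gamma&\alpha^*\end{pmatrix}
\begin{pmatrix}b_1&0\\b_2&0\\0&1\end{pmatrix}
=
\begin{pmatrix}a_1b_1+a_2\alpha b_2&-q\,a_2\gamma\\ \gamma b_2&\alpha^*\end{pmatrix}.
\end{equation}
Evaluating on the $u^x$ shows that $\Phi$ is equivariant:
\begin{equation}
\label{eq:Equivariance}
(\id\otimes\Phi)\delta_L=(\Delta\otimes\id\otimes\id)\Phi,\qquad
(\Phi\otimes\id)\delta_R=(\id\otimes\id\otimes\Delta)\Phi.
\end{equation}
Here $\Delta$ denotes the cocompositions $\cL\to\cO(\bbH)\odot\cL$ and $\cR\to\cR\odot\cO(\bbH)$.

\subsection{The base algebra}

Let $\cD\subset\cO(\bbG)$ be the subalgebra fixed by both $\delta_L$ and $\delta_R$.
It is the range of the conditional expectation
$$
E=(hr\otimes\id\otimes hr)(\Delta\otimes\id)\Delta,
$$
which compresses each $u^x$ to the subspace of $\bbH$-fixed vectors.
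By (F1), this subspace is spanned by a single unit vector when $x=V_{k,l}$.
Let $d_{k,l}$ be the corresponding diagonal coefficient of $u^x$.
The $d_{k,l}$ form a basis of $\cD$ which is orthogonal for $h$.
They are contractions in $C_u(\bbG)$, and they satisfy $\varepsilon(d_{k,l})=1$ and $d_{k,l}^*=d_{l,k}$.
We put
$$
c=d_{1,0}=u_{n+1,n+1},\qquad t=1-cc^*.
$$
By \eqref{eq:Model}, we have $\Phi(c)=\alpha^*$ and $\Phi(t)=\gamma^2$.

The algebra $\cD$ does not depend on $\sF$.
For $SU_q(3)$ itself, the following facts belong to the theory of spherical functions on quantum spheres \cite{NYM93}.
We prove them directly.

\begin{lem}
\label{lem:Disc}
\mbox{}
\begin{enumerate}[(1)]
\item
The elements $c^kc^{*l}$ form a basis of $\cD$, and $1-c^*c=q^2t$.
\item
There is a faithful normal state $\omega$ on $B(\ell^2)$ with $h=\omega\circ\Phi$ on $\cD$.
\item
$1-d_{k,k}\in t\,\bbC[t]$ for all $k\geq0$.
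\end{enumerate}
\end{lem}
\begin{proof}
Let $\cD_m$ be the span of the $d_{k,l}$ with $k+l\leq m$.
By (F2),
\begin{equation}
\label{eq:Triangular}
c^kc^{*l}\in\bbC d_{k,l}+\cD_{k+l-1}.
\end{equation}
The operator $\alpha^{*k}\alpha^l$ is a weighted shift of degree $k-l$ which annihilates $e_0,\dots,e_{l-1}$ but not $e_l$.
So these operators are linearly independent.
Counting dimensions, we see that the $c^kc^{*l}$ with $k+l\leq m$ form a basis of $\cD_m$, and that $\Phi$ is injective on $\cD$.
The relation in (1) now follows from $1-\alpha\alpha^*=q^2\gamma^2$.

This relation gives $tc=q^2ct$.
The degree of a weighted shift makes $\cD$ into a $\bbZ$-graded $*$-algebra, whose part of degree $d\geq0$ is $c^d\,\bbC[t]$.

For (2), note that the functionals $h(c\,\cdot\,)$ and $h(\,\cdot\,c)$ vanish on every $d_{k,l}$ except $d_{0,1}=c^*$.
Hence $h(cf)=\lambda h(fc)$ for all $f\in\cD$, where
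$$
\lambda=\frac{h(cc^*)}{h(c^*c)}=\frac{1-h(t)}{1-q^2h(t)}.
$$
Since $t=\sum_{j\leq n}u_{n+1,j}u_{n+1,j}^*\neq0$ and $h$ is faithful on $\cO(\bbG)$, we have $0<\lambda<1$.
For $d\geq1$, we get $h(c^dt^j)=\lambda q^{2j}h(c^dt^j)$, so $h$ vanishes in all non-zero degrees.
The moments $m_j=h(t^j)$ satisfy
$$
m_j-m_{j+1}=h(cc^*t^j)=\lambda h(c^*t^jc)=\lambda q^{2j}(m_j-q^2m_{j+1}).
$$
Thus $(1-\lambda q^{2j})m_j$ is independent of $j$, and
$$
m_j=\frac{1-\lambda}{1-\lambda q^{2j}}=(1-\lambda)\sum_{k\geq0}\lambda^kq^{2jk}.
$$
So the diagonal state $\omega$ with weights $(1-\lambda)\lambda^k$ satisfies (2).

Finally, by \eqref{eq:Triangular} and (1), $d_{k,k}$ is a scalar multiple of the component of $c^kc^{*k}$ orthogonal to $\cD_{2k-1}$.
This subspace is graded, and distinct degrees are orthogonal.
Hence $d_{k,k}$ has degree zero, so it is a polynomial in $t$.
Its constant term is $1$, because $\varepsilon(t)=0$ and $\varepsilon(d_{k,k})=1$.
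\end{proof}

\subsection{The connected corner}

Put $A=C_u(\bbG)$.
The maps $\delta_L$, $\delta_R$, $E$ and $\Phi$ extend to $A$, and $E(A)=C^*(c)$.

We first locate the spectrum of $t$ in an arbitrary quotient of $A$.
If $s\in\Spec(t)$ and $s\neq1$, then $1-s$ is a non-zero point of $\Spec(cc^*)$, and hence of $\Spec(c^*c)=1-q^2\Spec(t)$.
So $q^{-2}s\in\Spec(t)$.
As $0\leq t\leq1$, iterating from any $s>0$ must lead to the point $1$.
Therefore
\begin{equation}
\label{eq:Spectrum}
\Spec(t)\subseteq\{0\}\cup\{1,q^2,q^4,\dots\},\qquad\text{and }t=0\text{ unless }1\in\Spec(t).
\end{equation}

\begin{nota}
Let $p\in C^*(c)\subset A$ be the spectral projection of $t$ at $1$, and let $J\subset A$ be the closed ideal generated by $p$.
\end{nota}

We have $\Phi(p)=1\otimes e_{00}\otimes1$, and \eqref{eq:Spectrum} applied to $A/J$ shows that $t\in J$.
Since $pcc^*p=0$, we have $pc=0$.
Lemma \ref{lem:Disc}(1) then gives $pC^*(c)p=\bbC p$.
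Hence the only elements of $pAp$ fixed by $\delta_L$ and $\delta_R$ are the multiples of $p$.
In the language of \cite{JP19}, the algebra object underlying $pAp$ is connected.
This forces $\Phi$ to be injective on it.

\begin{prop}
\label{prop:Corner}
The map $\Phi$ restricts to isomorphisms $pAp\cong L\otimes e_{00}\otimes R$ and $J\cong L\otimes\cK\otimes R$.
\end{prop}
\begin{proof}
Let $\cS$ be the dense $*$-subalgebra of $pAp$ generated by $p\,\cO(\bbG)p$.
Then $\Phi(\cS)\subseteq\cL\odot\bbC e_{00}\odot\cR$.
For $i\leq n$, formula \eqref{eq:Model} gives
$$
\Phi(p\,u_{i,n+1}\,p)=-q\,a_{i2}\otimes e_{00}\otimes1,\qquad
\Phi(p\,u_{n+1,i}\,p)=1\otimes e_{00}\otimes b_{2i}.
$$
By Lemma \ref{lem:Relations}(1), the inclusion is an equality.

Since $p$ is invariant, $\cS$ is an $\cO(\bbH)$-bicomodule $*$-algebra, and \eqref{eq:Equivariance} holds on $\cS$.
So $\cI=\cS\cap\ker\Phi$ is both a $*$-ideal and a sub-bicomodule.
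Suppose $\cI\neq0$.
Then $\cI$ contains non-zero elements $f_j$ with $\delta_R(f_j)=\sum_if_i\otimes v^y_{ij}$ for some irreducible $y$.
The element $\sum_jf_jf_j^*$ is non-zero and $\delta_R$-invariant.
Thus the $\delta_R$-invariant part of $\cI$ is a non-zero $*$-algebra and a left comodule.
It contains non-zero elements $f'_i$ with $\delta_L(f_i')=\sum_jv^{y'}_{ij}\otimes f_j'$ for some irreducible $y'$.
Now $\sum_if_i'^*f_i'\in\cI$ is non-zero and invariant on both sides, so it is a multiple of $p$.
This contradicts $\Phi(p)\neq0$.

Hence $\Phi|_\cS$ has an inverse $\cL\odot\cR\to\cS$.
By Lemma \ref{lem:Nuclear}, this inverse extends to a $*$-homomorphism $L\otimes R\to pAp$, and by density the extension is inverse to $\Phi|_{pAp}$.

If $f\in J\cap\ker\Phi$ and $f'\in A$, then $(ff'p)^*(ff'p)\in pAp\cap\ker\Phi=0$.
So $fJ=0$, and $f=0$.
The image $\Phi(J)$ lies in the ideal $L\otimes\cK\otimes R$.
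It contains $L\otimes e_{00}\otimes R$ and is a bimodule over $\Phi(C^*(c))=1\otimes\cT\otimes1$, so it is all of this ideal.
\end{proof}

\begin{thm}
\label{thm:Model}
The map $\Phi$ identifies $C_r(\bbG)$ with $\Phi(A)$.
Under this identification,
$$
L\otimes\cK\otimes R\subseteq C_r(\bbG)\subseteq L\otimes\cT\otimes R,
\qquad
L^\infty(\bbG)=L''\vtimes B(\ell^2)\vtimes R'',
$$
and the Haar state is $h\otimes\omega\otimes h$.
\end{thm}
\begin{proof}
By \eqref{eq:Invariance} and \eqref{eq:Equivariance}, we have $\Phi\circ E=(h\otimes\id\otimes h)\circ\Phi$.
So Lemma \ref{lem:Disc}(2) gives
$$
h=h\circ E=\omega\circ\Phi\circ E=(h\otimes\omega\otimes h)\circ\Phi.
$$
The product state is faithful and normal on $L''\vtimes B(\ell^2)\vtimes R''$, and $\Phi(A)$ is weakly dense in this algebra by Proposition \ref{prop:Corner}.
The result follows from uniqueness of the GNS construction.
\end{proof}

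\section{Analytic properties}

We now prove the three parts of Theorem \ref{thm:Main} in turn.
Except in Section \ref{sec:Ozawa}, $\bbG$ is the quantum group of Definition \ref{defn:G}.
We identify $J$ with the ideal $L\otimes\cK\otimes R$ of $C_r(\bbG)$.

\subsection{The operator algebras}

The symbol map $\cT\to C(\bbT)$, given by $\alpha\mapsto z$ and $\gamma\mapsto0$, has kernel $\cK$ and admits a ucp section.
Tensoring with $L$ and $R$, we get a surjection
$$
\sigma:L\otimes\cT\otimes R\to C(\bbT,L\otimes R)
$$
with kernel $J$ and a ucp section $s$.
Put $Q=\sigma(C_r(\bbG))$.
By Theorem \ref{thm:Model}, $C_r(\bbG)=\sigma^{-1}(Q)$, so $s$ maps $Q$ into $C_r(\bbG)$.

\begin{lem}
\label{lem:Quotient}
The map $r$ extends to a $*$-homomorphism $C_r(\bbG)\to C_r(\bbH)$, and $Q$ has the {\rm CCAP}.
\end{lem}
\begin{proof}
The cocomposition $\cO(\bbH)\to\cL\odot\cR$ sends $v$ to $ab$.
It pulls the faithful state $h\otimes h$ back to the Haar state, so it extends to an embedding $C_r(\bbH)\subseteq L\otimes R$.
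By \eqref{eq:Model},
$$
\sigma(u)(z)=(a_1b_1+z\,a_2b_2)\oplus\overline z.
$$
At $z=1$ this is $v\oplus1$, which proves the first claim.

The diagonal torus of $SU_q(2)$ acts continuously on $R$ by state preserving automorphisms $\theta_z$, with $\theta_z(b)=\diag(z,\overline z)\,b$.
Define an injective endomorphism $\iota$ of $C(\bbT,L\otimes R)$ by $(\iota f)(z)=(\id\otimes\theta_z)(f(z^2))$.
Then
$$
\iota\sigma(u)(z)=zv\oplus\overline z^{\,2}.
$$
So $Q$ is isomorphic to the C*-subalgebra of $C(\bbT)\otimes C_r(\bbH)$ generated by $z^2$ and the $zv_{ij}$.
This is the fixed point algebra of the involution $z\mapsto-z$, $v\mapsto-v$, and hence the range of a conditional expectation.
Since $C_r(\bbH)$ has the CCAP \cite{DFY14}, so do $C(\bbT)\otimes C_r(\bbH)$ and $Q$.
\end{proof}

\begin{prop}
\label{prop:CCAP}
$C_r(\bbG)$ has the {\rm CCAP}, and $L^\infty(\bbG)$ has the weak* {\rm CCAP} and the Haagerup property.
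\end{prop}
\begin{proof}
Let $\varphi$ be a finite rank complete contraction on $L\otimes\cT\otimes R$, let $\psi$ be one on $Q$, and let $e\in J$ be a positive contraction.
For $f\in C_r(\bbG)$, put
$$
\Psi(f)=e^{1/2}\varphi(f)e^{1/2}+(1-e)^{1/2}\,s\psi\sigma(f)\,(1-e)^{1/2}.
$$
The first term lies in $J$, so $\Psi$ is a finite rank map of $C_r(\bbG)$ into itself.
It is the compression of $\varphi\oplus s\psi\sigma$ by the isometric column with entries $e^{1/2}$ and $(1-e)^{1/2}$, so it is completely contractive.

As $L\otimes\cT\otimes R$ is nuclear and $Q$ has the CCAP, we may let $\varphi$ and $\psi$ tend to the identity.
Then $\Psi(f)$ tends to
$$
e^{1/2}fe^{1/2}+(1-e)^{1/2}f(1-e)^{1/2}+(1-e)^{1/2}\big(s\sigma(f)-f\big)(1-e)^{1/2}.
$$
Now let $e$ run through a quasicentral approximate unit of $J$ \cite{Arv77}.
Since $s\sigma(f)-f\in J$, this expression converges to $f$ in norm.
This proves the CCAP.

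The remaining assertions hold because $L^\infty(\bbG)$ is the weak closure of the nuclear C*-algebra $J$, and hence injective.
\end{proof}

\subsection{A relative property (T) inequality}

The next theorem says that a state which is close to the counit on the single element $\chi_V$ is uniformly close to it on all the $d_{k,k}$.

\begin{thm}
\label{thm:RelativeT}
For every $k\geq0$, the following inequality holds in $C_u(\bbG)$:
$$
1-d_{k,k}\leq\frac{2}{n-2}\,\big(n+1-\re\chi_V\big).
$$
\end{thm}
\begin{proof}
By Proposition \ref{prop:Corner} and Theorem \ref{thm:Model}, the map $A\to A/J\oplus C_r(\bbG)$ is injective.
We check the inequality in each summand.

In $A/J$ we have $t=0$, so the left hand side vanishes by Lemma \ref{lem:Disc}(3).
The right hand side is positive, since $\chi_V$ is a sum of $n+1$ contractions.

In $C_r(\bbG)$, the Haar state is faithful, and the $SU(3)$ fusion rules give
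$$
h\big((\chi_V+\chi_V^*)^{2j}\big)=\dim\Hom\big(1,(V\oplus\overline V)^{\otimes2j}\big)\leq6^{2j}.
$$
Hence $\re\chi_V\leq3$ there.
So the right hand side is at least $2$, while the left hand side is at most $2$.
\end{proof}

\begin{cor}
\label{cor:NotHaagerup}
$\hG$ does not have the Haagerup property.
\end{cor}
\begin{proof}
If $\mu$ is a $c_0$ state on $C_u(\bbG)$, then $|\mu(d_{k,k})|\leq\|\widehat\mu(V_{k,k})\|\to0$.
Theorem \ref{thm:RelativeT} gives $n+1-\re\mu(\chi_V)\geq(n-2)/2>0$.
Since $\varepsilon(\chi_V)=n+1$, no net of such states converges to $\varepsilon$.
\end{proof}

\subsection{Extending an argument of Ozawa}
\label{sec:Ozawa}

In this section, $\bbH\subset\bbG$ is any closed quantum subgroup whose restriction map extends to $r:C_r(\bbG)\to C_r(\bbH)$.
Let $\cO(\bbG/\bbH)$ be the subalgebra of $\cO(\bbG)$ fixed by $\delta_R=(\id\otimes r)\Delta$, and let $L^\infty(\bbG/\bbH)$ be its weak closure.
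The \emph{adjoint action} of $\hG$ is given by the maps
$$
\beta_x(f)=u^x(1\otimes f)u^{x*},\qquad x\in\Rep(\bbG).
$$
If $f\in\cO(\bbG/\bbH)$ and $v=(\id\otimes r)(u^x)$, then
$$
(\id\otimes\delta_R)\beta_x(f)=u^x_{12}v_{13}f_2v_{13}^*u^{x*}_{12}=\beta_x(f)\otimes1.
$$
So $\beta_x$ maps $\cO(\bbG/\bbH)$ into $B(H_x)\odot\cO(\bbG/\bbH)$, and similarly for the weak closure.
A bounded functional $m$ on $L^\infty(\bbG/\bbH)$ is \emph{invariant} if $(\id\otimes m)\beta_x(f)=m(f)1$ for all $x$ and $f$.

The idea of the following proof is due to Ozawa \cite{Oza12}.
An approximate identity with the best possible constant cannot be improved by averaging it with a translate, so uniform convexity makes it almost invariant.
We apply this to a smaller norm, obtained by composing multipliers with $r$.
This replaces averaging over an amenable normal subgroup.

\begin{proof}[Proof of Theorem \ref{thm:InvariantState}]
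For a finitely supported functional $\mu$, put
$$
T_\mu=r\circ\Theta_\mu=(\mu\otimes r)\Delta:C_r(\bbG)\to B(L^2(\bbH)).
$$
Then $\|T_\mu\|_\cb\leq\|\Theta_\mu\|_\cb$, and
\begin{equation}
\label{eq:Scalar}
T_\mu(f)=\mu(f)1\qquad\text{for }f\in\cO(\bbG/\bbH).
\end{equation}

\emph{Step 1: an optimal net.}
Let $\Lambda$ be the infimum of all $C$ such that $\varepsilon$ is a pointwise limit of finitely supported functionals $\mu$ with $\|T_\mu\|_\cb\leq C$.
By \eqref{eq:Scalar} and weak amenability, $1\leq\Lambda<\infty$.
Every net of finitely supported functionals $\nu_i\to\varepsilon$ satisfies
\begin{equation}
\label{eq:Optimal}
\liminf_i\|T_{\nu_i}\|_\cb\geq\Lambda.
\end{equation}
After rescaling, we find such a net $\mu_i\to\varepsilon$ with $\|T_{\mu_i}\|_\cb\leq\Lambda$.
Taking hermitian parts, we may assume that each $\mu_i$, and hence each $T_{\mu_i}$, is $*$-preserving.

By the factorization theorem for completely bounded maps \cite[Appendix B]{BO08}, we can write $T_{\mu_i}=Y_1^*\pi(\,\cdot\,)Y_2$ with $\pi$ a unital representation and $\|Y_1\|,\|Y_2\|\leq\Lambda^{1/2}$.
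Since $T_{\mu_i}$ is $*$-preserving, it also equals $Y_2^*\pi(\,\cdot\,)Y_1$.
Let $\pi_i=\pi\oplus\pi$, let $S_i$ be the unitary which exchanges the two summands, and let $X_i=2^{-1/2}\binom{Y_1}{Y_2}$.
Then $S_i$ commutes with $\pi_i$, and
$$
T_{\mu_i}(f)=X_i^*S_i\pi_i(f)X_i,\qquad\|X_i\|^2\leq\Lambda.
$$

\emph{Step 2: translation.}
Fix $x\in\Rep(\bbG)$ of dimension $d$.
Write $u=u^x$, $v=(\id\otimes r)(u)$ and $U_i=(\id\otimes\pi_i)(u)$.
With $\tr$ the normalized trace on $B(H_x)$, put
$$
\widetilde X_i=U_i(1\otimes X_i)v^*,\qquad X_i'=(\tr\otimes\id)(\widetilde X_i).
$$
Both operators have norm at most $\Lambda^{1/2}$.
For $f\in\cO(\bbG)$, the identity $(\id\otimes\Delta)(u)=u_{12}u_{13}$ gives
$$
(\id\otimes T_{\mu_i})\big((1\otimes f)u\big)\,v^*=(\id\otimes\mu_i\otimes r)\big(\Delta(f)_{23}u_{12}\big).
$$
Applying $\tr\otimes\id$, we obtain
$$
X_i^*S_i\pi_i(f)X_i'=T_{\mu_i'}(f),\qquad\text{where }\mu_i'=d^{-1}\mu_i(\,\cdot\,\chi_x).
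$$
The functionals $\mu_i'$ are finitely supported and converge to $\varepsilon$.
Applying \eqref{eq:Optimal} to $(\mu_i+\mu_i')/2$ shows that $\|X_i+X_i'\|\to2\Lambda^{1/2}$.
Choose unit vectors $\eta_i\in L^2(\bbH)$ with $\|(X_i+X_i')\eta_i\|\to2\Lambda^{1/2}$.
Expanding the square, we see that $\re\langle X_i'\eta_i,X_i\eta_i\rangle\to\Lambda$.
For an orthonormal basis $(\xi_j)$ of $H_x$, it follows that
$$
\frac1d\sum_{j}\big\|\widetilde X_i(\xi_j\otimes\eta_i)-\xi_j\otimes X_i\eta_i\big\|^2
\leq2\Lambda-2\re\langle X_i'\eta_i,X_i\eta_i\rangle\longrightarrow0.
$$
Let $I_i:H_x\to H_x\otimes L^2(\bbH)$ be the isometry $\xi\mapsto\xi\otimes\eta_i$.
We have shown that
$$
\epsilon_i:=\big\|\widetilde X_iI_i-(1\otimes X_i)I_i\big\|\longrightarrow0.
$$

\emph{Step 3: almost invariance.}
For $f\in\cO(\bbG/\bbH)$, consider the operator
$$
N=U_i\big(1\otimes S_i\pi_i(f)\big)U_i^*=(1\otimes S_i)\,(\id\otimes\pi_i)(\beta_x(f)),
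$$
whose norm is at most $\|f\|$.
Using the two expressions for $N$ together with \eqref{eq:Scalar}, we find
\begin{align*}
I_i^*\widetilde X_i^*\,N\,\widetilde X_iI_i&=I_i^*\,v(1\otimes T_{\mu_i}(f))v^*\,I_i=\mu_i(f)1,\\
I_i^*(1\otimes X_i)^*\,N\,(1\otimes X_i)I_i&=I_i^*\,(\id\otimes T_{\mu_i})(\beta_x(f))\,I_i=(\id\otimes\mu_i)\beta_x(f).
\end{align*}
Therefore
$$
\big\|(\id\otimes\mu_i)\beta_x(f)-\mu_i(f)1\big\|\leq2\Lambda^{1/2}\epsilon_i\|f\|,
\qquad|\mu_i(f)|\leq\Lambda\|f\|.
$$
Since $\mu_i$ is normal, both estimates extend to all $f\in L^\infty(\bbG/\bbH)$ by the Kaplansky density theorem.
The net $(\mu_i)$ does not depend on $x$.
So any weak* cluster point $m$ of $(\mu_i)$ in $L^\infty(\bbG/\bbH)^*$ is hermitian and invariant, with $m(1)=1$.

\emph{Step 4: positivity.}
Let $m=m_+-m_-$ be the Jordan decomposition.
For a state $\theta$ on $B(H_x)$, the positive functionals $(\theta\otimes m_\pm)\beta_x$ have difference $m$ and norms $\|m_\pm\|$.
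By uniqueness of the Jordan decomposition, they equal $m_\pm$.
Thus $m_+$ is invariant, and $m_+(1)\geq1$.
Its normalization is the required state.
\end{proof}

\subsection{Proof of the main theorem}

We return to the quantum group of Definition \ref{defn:G}.

\begin{prop}
\label{prop:NotWeaklyAmenable}
$\hG$ is not weakly amenable.
\end{prop}
\begin{proof}
Suppose it is.
By Lemma \ref{lem:Quotient} and Theorem \ref{thm:InvariantState}, there is an invariant state $m$ on $L^\infty(\bbG/\bbH)$.

The algebra $\cO(\bbG/\bbH)$ is the range of $(\id\otimes h)\delta_R$ on $\cO(\bbG)$.
By \eqref{eq:Invariance} and \eqref{eq:Equivariance}, this map is the restriction of the normal conditional expectation $\id\otimes\id\otimes h(\,\cdot\,)1$ in the model of Theorem \ref{thm:Model}.
Hence
$$
L^\infty(\bbG/\bbH)=L''\vtimes B(\ell^2)\otimes1.
$$
In particular, it contains $L=L\otimes1\otimes1$.
An element $f\in L$ commutes with the entries of the second and third factors in \eqref{eq:Model}, so
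$$
\beta_V(f)=a(1\otimes f)a^*\oplus f.
$$
Thus $m|_L$ is a state of the kind excluded by Lemma \ref{lem:NoInvariantState}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Take $\sF$ as in Example \ref{ex:Existence}, so that $\bbG$ has a generating representation of dimension $5$.
Parts (1), (2) and (3) are Proposition \ref{prop:CCAP}, Corollary \ref{cor:NotHaagerup} and Proposition \ref{prop:NotWeaklyAmenable}.
\end{proof}

\section{Applications}

We finish with the two corollaries from the introduction, and with an approximation property that $\hG$ does have.

\subsection{Monoidal equivalence}

\begin{proof}[Proof of Corollary \ref{cor:Monoidal}]
The quantum group $SU_q(3)$ is coamenable \cite[\S2.7]{NT13}.
Its counit is therefore a pointwise limit of finitely supported states, so its dual is weakly amenable and has the Haagerup property.
It is monoidally equivalent to $\bbG$, whose dual has neither property.
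\end{proof}

\begin{rem}
The only hypothesis on $\sF$ in Notation \ref{nota:Linking} was $n\geq3$.
So the conclusions of Theorem \ref{thm:Main} hold for $\sF\rho$ whenever the unitary fiber functor $\sF$ does not preserve the dimension of $W$.
\end{rem}

\subsection{Full factors}

\begin{proof}[Proof of Corollary \ref{cor:Full}]
Consider the free product $\hG*\bbZ$.
Its von Neumann algebra is the reduced free product $M=(L^\infty(\bbG),h)*(L\bbZ,\tau)$ \cite{Wan95}.
We use three results on free products with respect to faithful normal states.
The free product of a diffuse algebra with a non-trivial one is a full factor \cite{Ued11}.
A free product of hyperfinite algebras has the weak* CCAP \cite{RX06}.
The Haagerup property is preserved by free products \cite{CS15b}.
All three apply to $M$, by Proposition \ref{prop:CCAP} and its proof.

On the other hand, weak amenability and the Haagerup property would pass from $\hG*\bbZ$ to $\hG$, by restricting functionals to the Hopf $*$-subalgebra $\cO(\bbG)$.
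So $\hG*\bbZ$ has neither.
\end{proof}

\subsection{The approximation property}

A discrete quantum group has the Haagerup--Kraus \emph{approximation property} if the identity multiplier lies in the weak* closure of $\{\Theta_\mu:\mu\in L^\infty(\bbG)_*\}$ in the space of completely bounded multipliers \cite{DKV24}.
On sets bounded in the cb norm, pointwise convergence implies weak* convergence.

\begin{prop}
\label{prop:AP}
$\hG$ has the approximation property.
\end{prop}
\begin{proof}
Let $(\nu_i)$ witness the weak amenability of $\widehat\bbH$.
By Lemma \ref{lem:Quotient}, each $\nu_i\circ r$ is bounded on $C_r(\bbG)$, so it is a pointwise limit of a bounded net of normal functionals.
Hence $\Theta_{\nu_i\circ r}$ lies in the above weak* closure.

The map $\delta_L:C_r(\bbG)\to C_r(\bbH)\otimes C_r(\bbG)$ preserves the Haar states, so it is injective.
Since $\delta_L\circ\Theta_{\nu_i\circ r}=(\Theta_{\nu_i}\otimes\id)\circ\delta_L$, we get $\|\Theta_{\nu_i\circ r}\|_\cb\leq\|\Theta_{\nu_i}\|_\cb$.
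As $\nu_i\circ r\to\varepsilon$ pointwise, these multipliers converge weak* to the identity.
\end{proof}

\end{document}
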